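\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathbf{p}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dtv}{\operatorname{d}_{\rm TV}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}

\title{Distributed Simulation and Triangle Detection by Broadcast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each of $n$ players knows the neighborhood of one vertex of a graph, and every message a player sends is heard by all the others. How much must they communicate to decide whether the graph contains a triangle? Drucker, Kuhn, and Oshman (2014) showed that deterministic protocols with logarithmic bandwidth need $n^{1-o(1)}$ rounds. For randomized protocols no polynomial lower bound was known, since their reduction would require progress on set disjointness in the number-on-forehead model.

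We prove that randomized protocols must broadcast $n^2/2^{O(\sqrt{\log n})}$ bits in total. The randomized round complexity of triangle detection is therefore $n^{1-o(1)}$, both in the broadcast congested clique and in broadcast CONGEST. In the broadcast congested clique, a fixed subgraph is this hard to detect if and only if it is not bipartite.

The proof resembles the simulate-and-infer strategy of Acharya, Canonne, and Tyagi. If the communication is small, two players can modify a random triangle-free input by local resampling so as to simulate a random input with a triangle, without changing the transcript.
\end{abstract}

\tableofcontents

\section{Introduction}

The members of a large organization each keep a private list of their contacts. They want to learn whether some three of them are all in contact with one another, and their only means of communication is a shared channel that everybody hears. Reading out all the lists would settle the matter. Can they manage with much less, if they may toss coins and occasionally be wrong?

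This is \emph{triangle detection}, one of the basic problems of distributed computing under bandwidth constraints (see the survey~\cite{CH22}). In the \emph{broadcast congested clique}, each of the $n$ vertices sends one $\ell$-bit message per round to everybody. In \emph{broadcast CONGEST}, that message reaches only its neighbors. In both models $\lceil n/\ell\rceil$ rounds suffice.

For cliques on four or more vertices, reductions from two-party set disjointness give strong lower bounds~\cite{DKO14}. These reductions fail for triangles: however the vertices are divided between two parties, one party holds two vertices of any triangle and so sees all of it. Drucker, Kuhn, and Oshman~\cite{DKO14} instead gave a reduction from three-party number-on-forehead (NOF) disjointness, on a universe of size $M=n^{2-o(1)}$. The deterministic complexity of that problem is $\Omega(M)$~\cite{RY15}, which gives $n^{1-o(1)}$ rounds when $\ell=O(\log n)$. The best known randomized lower bound is only $\Omega(\sqrt M)$~\cite{Sherstov14}, which is fewer bits than the players send in one round.

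\begin{question}\label{q:main}
Can a randomized broadcast protocol with $\ell=O(\log n)$ detect triangles in $O(n^{1-\varepsilon})$ rounds, for some constant $\varepsilon>0$?
\end{question}

We show that it cannot. Our argument resembles an idea from distributed statistical inference. Acharya, Canonne, and Tyagi~\cite{ACT18} observed that constrained players can jointly produce a sample from a distribution that none of them knows. Once such a \emph{distributed simulation} is available, any inference rule can be run on its output. They use this \emph{simulate-and-infer} strategy to design protocols, whereas we use a simulation to rule them out. We construct a distributed simulation that turns a random no-instance into a random yes-instance and leaves the transcript alone. An inference rule that reads the transcript then cannot be right on both.

\subsection{Main results}

Our lower bound counts the total number of bits broadcast. It places no restriction on the number of rounds or on who speaks when.

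\begin{theorem}\label{thm:triangle}
Every public-coin blackboard protocol that detects triangles in $n$-vertex graphs with error probability at most $1/3$ has cost at least $n^2/2^{O(\sqrt{\log n})}$. This holds even for tripartite graphs with at most one triangle. Consequently, randomized triangle detection with $\ell$-bit messages requires
\[
\frac{n}{\ell\cdot 2^{O(\sqrt{\log n})}}
\]
rounds, both in the broadcast congested clique and in broadcast CONGEST.
\end{theorem}

This matches the deterministic bound of~\cite{DKO14} and is optimal up to the factor $2^{O(\sqrt{\log n})}$. To our knowledge, the best published randomized bounds were $\Omega(\log\log n)$ rounds for broadcast CONGEST, inherited from~\cite{AS25}, and the impossibility of a single round for the broadcast congested clique.

The theorem leads to a classification of the subgraphs for which broadcasting the whole graph is essentially optimal.

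\begin{corollary}\label{cor:dichotomy}
Fix a graph $H$ and let $\ell=\Theta(\log n)$. Deciding whether the input contains $H$ as a subgraph has randomized round complexity $n^{1-o(1)}$ in the broadcast congested clique if and only if $H$ is not bipartite.
\end{corollary}

Both statements come from a tight bound for a problem that we call \emph{grid disjointness}. The input consists of three $N\times N$ Boolean matrices $a,b,c$, and the task is to decide whether $a_{ij}=b_{ij}=c_{ij}=1$ for some $(i,j)$. There are $2N+1$ players. Row player $i$ sees row $i$ of $a$ and $c$. Column player $j$ sees column $j$ of $b$ and $c$. A \emph{center} sees all of $a$ and $b$.

\begin{theorem}\label{thm:grid}
Every public-coin blackboard protocol for grid disjointness with error probability at most $1/3$ has cost $\Omega(N^2)$, even if at most one cell $(i,j)$ has $a_{ij}=b_{ij}=c_{ij}=1$.
\end{theorem}

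Merging the row players into one party and the column players into another gives NOF disjointness. Our proof needs them to stay separate, so it gives no new NOF lower bound.

\subsection{Proof techniques}

Draw a random no-instance and choose a random cell $(u,w)$. The three bits in this cell form one of the seven \emph{patterns} other than $111$. If the protocol uses $o(N^2)$ bits, averaging over the cell shows that the transcript hardly distinguishes these seven patterns. The difficulty is to reach the eighth, which has probability zero. We cannot simply flip a bit of $110$, because a player who announces the parity of its input would then change the transcript. Other bits have to be changed to compensate.

\paragraph{Simulation among the seven patterns.}
We split the other players at random into two sides, $\sY$ and $\sZ$, with the center on side $\sY$. We condition on the transcript and on the bits shared across the split. The two sides now interact only through $u$ and $w$. Let $y_1,y_2$ be the bits that $u$ and $w$ share with side $\sY$, and let $z_1,z_2$ be those they share with side $\sZ$.

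We also reveal the inputs of a random number of players. After this, the pairs $(y_1,z_1)$ and $(y_2,z_2)$ may still be strongly correlated. However, nearly all that one pair says about the other is already contained in either of its halves. So $u$ and $w$ can simulate a change of $c_{uw}$ without communicating: each keeps its $y_i$ and draws a new $z_i$. The rule for $u$ depends on $a_{uw}$ but not on $b_{uw}$, and the reverse holds for $w$.

\paragraph{Simulation of the eighth pattern.}
The rule for $u$ when $a_{uw}=1$ and the rule for $w$ when $b_{uw}=1$ are both defined by no-instances. We show that using them together takes $110$ to $111$. To do so we replace each of the two players by two copies, one for each value of its bit. This gives four simulations on one probability space, three of which are known to be accurate. An identity between their likelihood ratios shows that the fourth is accurate too. The error grows by only a constant factor, which is why Theorem~\ref{thm:grid} is tight.

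\subsection{Related prior work}

We discuss triangle detection first, then disjointness, and then work related to our method.

\paragraph{Triangle detection.}
The closest work is~\cite{DKO14}, and our reduction in Section~\ref{sec:triangle} is a variant of theirs. Like theirs, it rests on the constructions of Behrend~\cite{Behrend46} and Ruzsa and Szemer\'edi~\cite{RS78}. That paper also contains the upper bound in Corollary~\ref{cor:dichotomy}, and the lower bound for larger cliques and longer odd cycles. One-round lower bounds in various models appear in~\cite{BMRT14,ACKL20,FGKO18}. Assadi and Sundaresan~\cite{AS25} proved a lower bound of $\Omega(\log\log n)$ rounds in CONGEST, where a vertex may send different messages to different neighbors.

With such unicast messages, $\tilde O(n^{1/3})$ rounds suffice in CONGEST~\cite{CS19} and $O(n^{0.158})$ rounds suffice in the congested clique~\cite{CKKLPS19}. Theorem~\ref{thm:triangle} thus separates unicast from broadcast for randomized triangle detection. A polynomial lower bound in unicast CONGEST would imply new circuit lower bounds~\cite{EFFKO19}, and we claim nothing about that model.

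\paragraph{Set disjointness.}
Our hard distribution, in which an auxiliary variable names a bit that is forced to zero, follows Bar-Yossef, Jayram, Kumar, and Sivakumar~\cite{BJKS04}. Their cut-and-paste lemma passes from no-patterns to the yes-pattern when the players have disjoint inputs. Our simulation theorem plays this role when every bit is seen by two players. The identity behind it is related to the cube arguments of NOF communication~\cite{BNS92}. Regularity methods have recently given new NOF lower bounds for other problems~\cite{KLM24,WWY26}, but we do not use them.

\paragraph{Distributed simulation and pinning.}
Our argument resembles the simulate-and-infer strategy of~\cite{ACT18}, who also use the device of replacing a player by two copies. Their setting, in which players send a few bits about independent samples to a referee, differs from ours. We therefore prove the simulation theorem we need from scratch. Simulating a joint distribution by local randomized maps is known as non-interactive simulation~\cite{KA16}, and our condition (D3) below is an approximate form of double Markovity~\cite{CK11}. The idea that revealing a random number of variables weakens correlations is known as pinning, and is due to Montanari~\cite{Montanari08} and Raghavendra and Tan~\cite{RT12}.

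\subsection{Organization}

Sections~\ref{sec:prelim} and~\ref{sec:model} fix the notation and the model. Section~\ref{sec:simulation} proves the simulation theorem, which concerns eight probability distributions and makes no reference to protocols. Section~\ref{sec:grid} applies it to prove Theorem~\ref{thm:grid}, and Section~\ref{sec:triangle} deduces Theorem~\ref{thm:triangle}. Corollary~\ref{cor:dichotomy} is proved in Appendix~\ref{app:subgraphs}.

\section{Preliminaries}\label{sec:prelim}

All distributions in our proofs are on finite sets. We write $P\approx_\delta Q$ if the total variation distance $\dtv(P,Q)$ is at most $\delta$. Applying the same randomized map to $P$ and $Q$ does not increase this distance. Information is measured in bits, and we use Pinsker's inequality in the form $D(P\|Q)\ge 2\dtv(P,Q)^2$.

We identify a set of coordinates of a random vector with the values in those coordinates.

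\begin{fact}\label{fact:info}
Let $X$ be a vector of independent bits, let $\Pi$ be a function of $X$ taking at most $2^T$ values, and let $S,V,V'$ be sets of coordinates.
\begin{enumerate}[(i)]
\item If $V$ and $V'$ are disjoint, then $I(V;\Pi\mid S,V')-I(V;\Pi\mid S)=I(V;V'\mid \Pi,S)\ge0$.
\item If $V_1,\dots,V_k$ are disjoint subsets of $V$, then $\sum_i I(V_i;\Pi\mid S)\le I(V;\Pi\mid S)\le T$.
\end{enumerate}
\end{fact}
\begin{proof}
For (i), expand $I(V;\Pi,V'\mid S)$ in both orders and use $I(V;V'\mid S)=0$. Part (ii) follows from the chain rule and (i).
\end{proof}

Throughout, a fraction with denominator zero is defined to be zero. For $r>0$ let $\psi(r)=\min\{1,|\ln r|\}$, and let $\psi(0)=1$. Both $\psi(rr')$ and $\psi(r/r')$ are at most $\psi(r)+\psi(r')$. Since $(1-r)_+\le\psi(r)\le2|1-r|$, any two distributions satisfy
\begin{equation}\label{eq:psi}
\dtv(P,Q)\ \le\ \E_{\xi\sim P}\,\psi\!\left(\frac{Q(\xi)}{P(\xi)}\right)\ \le\ 4\dtv(P,Q).
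\end{equation}

\section{Blackboard and Broadcast Protocols}\label{sec:model}

Each player sees a set of input bits, called its \emph{view}. For a graph problem, the view of a vertex is its row of the adjacency matrix. In grid disjointness, every bit lies in exactly two views:
\begin{center}
\begin{tabular}{ll}
$a_{ij}$ & is shared by row $i$ and the center,\\
$b_{ij}$ & is shared by column $j$ and the center,\\
$c_{ij}$ & is shared by row $i$ and column $j$.
\end{tabular}
\end{center}

\paragraph{Blackboard protocols.}
In a deterministic protocol, the bits written so far determine either the output or the player who writes next. That player writes one bit, which depends on its view and on the blackboard. The final content of the blackboard is the \emph{transcript} $\Pi$, and the \emph{cost} is its maximum length. A public-coin protocol is a distribution over deterministic ones, and its cost is the largest of their costs.

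The only structural property we use is the following standard one. For every transcript $\pi$ of a deterministic protocol there are sets $\mathcal V_v(\pi)$ such that
\begin{equation}\label{eq:rectangle}
\Pi=\pi\quad\Longleftrightarrow\quad\text{the view of every player $v$ lies in $\mathcal V_v(\pi)$.}
\end{equation}
Indeed, take $\mathcal V_v(\pi)$ to be the set of views on which $v$ would write the bits that $\pi$ attributes to it.

\paragraph{Broadcast rounds.}
In the two distributed models, the usual requirement is that some vertex reports a triangle if and only if there is one. An algorithm with $r$ rounds and $\ell$-bit messages, in either model, gives a blackboard protocol of cost $O(n(r\ell+1))$: write down all the messages, and then all the verdicts.

\section{Distributed Simulation of the Missing Pattern}\label{sec:simulation}

In this section we consider eight distributions $\p_x$, indexed by the patterns $x=abc\in\{0,1\}^3$, of a tuple $(\omega,y_1,y_2,z_1,z_2)$. Think of $\omega$ as public. Player 1 holds $(y_1,z_1)$ and knows $(a,c)$, while player 2 holds $(y_2,z_2)$ and knows $(b,c)$. We write $y=(y_1,y_2)$ and $z=(z_1,z_2)$, and we call the patterns other than $111$ \emph{no-patterns}.

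\begin{definition}\label{def:decoupled}
The family $(\p_x)$ is \emph{$\delta$-decoupled} if the following conditions hold.
\begin{enumerate}[label=(D\arabic*)]
\item There are nonnegative functions such that, for all eight patterns,
\[
\p_{abc}(\omega,y,z)=A_{ab}(\omega,y_1,y_2)\,B(\omega,z_1,z_2)\,f_{ac}(\omega,y_1,z_1)\,g_{bc}(\omega,y_2,z_2).
\]
\item Let $x,x'$ be no-patterns that differ in one coordinate. The marginals of $\p_x$ and $\p_{x'}$ are within distance $\delta$ on $(\omega,y_2,z)$ if that coordinate is $a$, on $(\omega,y_1,z)$ if it is $b$, and on $(\omega,y)$ if it is $c$.
\item Let $x$ be a no-pattern and $i\in\{1,2\}$. Replacing $z_i$ by a fresh draw from $\p_x(z_i\mid\omega,y_i)$ changes $\p_x$ by at most $\delta$ in total variation. So does replacing $y_i$ by a fresh draw from $\p_x(y_i\mid\omega,z_i)$.
\end{enumerate}
\end{definition}

Only (D1) mentions $\p_{111}$. Define the channels
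\begin{align*}
K_1^{ac}&=\p_{a0c}(z_1\mid\omega,y_1), & K_2^{bc}&=\p_{0bc}(z_2\mid\omega,y_2),\\
L_1^{ac}&=\p_{a0c}(y_1\mid\omega,z_1), & L_2^{bc}&=\p_{0bc}(y_2\mid\omega,z_2),
\end{align*}
choosing an arbitrary distribution whenever the condition has probability zero. Each channel comes from a no-pattern, and each can be applied by one player alone. The result of this section is that two of them simulate $\p_{111}$.

\begin{theorem}\label{thm:simulation}
Let $(\p_x)$ be $\delta$-decoupled. Draw $(\omega,y,z)$ from $\p_{110}$, and let each player $i$ independently replace $z_i$ by a draw from $K_i^{11}(\cdot\mid\omega,y_i)$. The resulting distribution is within $239\delta$ of $\p_{111}$. In particular, the marginals of $\omega$ under $\p_{110}$ and $\p_{111}$ are within $239\delta$.
\end{theorem}

As a warm-up, suppose that $y$ and $z$ are absent. Each factor in (D1) ignores one of $a,b,c$, so
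\[
\p_{111}\,\p_{100}\,\p_{010}\,\p_{001}=\p_{000}\,\p_{110}\,\p_{101}\,\p_{011}
\]
at every $\omega$. If seven of these numbers are positive and nearly equal, the eighth is close to them. In general the seven distributions can be far apart as distributions of the full tuple, so we must evaluate them at different points. The channels will supply those points.

\begin{lemma}\label{lem:local}
For every no-pattern $abc$,
\[
\p_{abc}\approx_{6\delta}\p_{abc}(\omega,y)\,K_1^{ac}K_2^{bc}
\qquad\text{and}\qquad
\p_{abc}\approx_{6\delta}\p_{abc}(\omega,z)\,L_1^{ac}L_2^{bc}.
\]
\end{lemma}
\begin{proof}
By (D2), the marginals of $\p_{abc}$ and $\p_{a0c}$ on $(\omega,y_1,z_1)$ are within $\delta$. Hence the distance between $\p_{abc}(z_1\mid\omega,y_1)$ and $K_1^{ac}$, averaged over $(\omega,y_1)\sim\p_{abc}$, is at most $2\delta$. Together with (D3), this shows that resampling $z_1$ from $K_1^{ac}$ changes $\p_{abc}$ by at most $3\delta$. The same holds for resampling $z_2$ from $K_2^{bc}$. By data processing and the triangle inequality, doing both changes $\p_{abc}$ by at most $6\delta$. The second statement is proved in the same way.
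\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
We proceed in three steps. To lighten the notation we omit $\omega$ from the arguments of channels and factors.

\paragraph{Three accurate simulations.}
For $a,b\in\{0,1\}$, define two distributions of $(\omega,y,z,z')$:
\begin{align*}
P_{ab}&=\p_{ab0}(\omega,y,z)\;K_1^{a1}(z_1'\mid y_1)\,K_2^{b1}(z_2'\mid y_2),\\
Q_{ab}&=\p_{ab1}(\omega,y,z')\;K_1^{a0}(z_1\mid y_1)\,K_2^{b0}(z_2\mid y_2).
\end{align*}
The first simulates a change of $c$ from $0$ to $1$, and the second simulates the reverse change. If $ab\ne11$, then Lemma~\ref{lem:local} and (D2) give
\begin{equation}\label{eq:three}
P_{ab}\approx_{6\delta}\p_{ab0}(\omega,y)K_1^{a0}K_2^{b0}K_1^{a1}K_2^{b1}
\approx_{\delta}\p_{ab1}(\omega,y)K_1^{a0}K_2^{b0}K_1^{a1}K_2^{b1}
\approx_{6\delta}Q_{ab}.
\end{equation}
We will show that $P_{11}\approx_{239\delta}Q_{11}$. The theorem then follows by discarding $z$.

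\paragraph{Two copies of each player.}
Draw $(\omega,z_1,z_2)$ from $\p_{000}$. For each $a\in\{0,1\}$ and each $b\in\{0,1\}$, using independent randomness, draw
\begin{align*}
y_1^a&\sim L_1^{a0}(\cdot\mid z_1), & z_1^a&\sim K_1^{a1}(\cdot\mid y_1^a),\\
y_2^b&\sim L_2^{b0}(\cdot\mid z_2), & z_2^b&\sim K_2^{b1}(\cdot\mid y_2^b).
\end{align*}
Pairing copy $a$ of player 1 with copy $b$ of player 2 gives the point
\[
\xi_{ab}=\big(\omega,\ (y_1^a,y_2^b),\ (z_1,z_2),\ (z_1^a,z_2^b)\big).
\]
Every $ab0$ is a no-pattern. By (D2), the marginals of $\p_{000}$ and $\p_{ab0}$ on $(\omega,z)$ are within $2\delta$. The second part of Lemma~\ref{lem:local} therefore gives
\begin{equation}\label{eq:four}
\operatorname{law}(\xi_{ab})\approx_{8\delta}P_{ab}\qquad\text{for all four pairs $ab$.}
\end{equation}
Let $h=(\omega,z_1,y_1^0,z_1^0,y_1^1,z_1^1)$ collect everything held by the two copies of player 1. Even given $h$, the outputs of the two copies of player 2 look alike.

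\begin{claim}\label{clm:swap}
$\operatorname{law}(h,z_2^0)\approx_{43\delta}\operatorname{law}(h,z_2^1)$.
\end{claim}
\begin{proof}
The rest of $h$ is generated from $(\omega,z_1)$ by fresh randomness. It is therefore enough to compare the laws of $(\omega,z_1,z_2^b)$ for $b=0,1$. By \eqref{eq:four} and \eqref{eq:three}, this law is within $21\delta$ of the marginal of $Q_{0b}$ on $(\omega,z_1,z_2')$. That marginal is obtained by drawing $(\omega,y_1,z_2')$ from $\p_{0b1}$ and then drawing $z_1$ from $K_1^{00}(\cdot\mid y_1)$. By (D2) for the patterns $001$ and $011$, the two choices of $b$ give results within $\delta$. The total is $21\delta+\delta+21\delta$.
\end{proof}

\paragraph{The fourth likelihood ratio.}
Let $r_{ab}=Q_{ab}(\xi_{ab})/P_{ab}(\xi_{ab})$. Since $0\le\psi\le1$, equations \eqref{eq:psi}, \eqref{eq:three}, and \eqref{eq:four} imply
\begin{equation}\label{eq:sixty}
\E\,\psi(r_{ab})\le4\cdot13\delta+8\delta=60\delta\qquad\text{for $ab\neq11$.}
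\end{equation}
We now use (D1). Whenever $P_{ab}(\xi_{ab})>0$, the factor $A_{ab}$ cancels and
\[
r_{ab}=\alpha_a\,\beta_b\,\frac{B(z_1^a,z_2^b)}{B(z_1,z_2)},
\]
where
\[
\alpha_a=\frac{f_{a1}(y_1^a,z_1^a)\,K_1^{a0}(z_1\mid y_1^a)}{f_{a0}(y_1^a,z_1)\,K_1^{a1}(z_1^a\mid y_1^a)},
\qquad
\beta_b=\frac{g_{b1}(y_2^b,z_2^b)\,K_2^{b0}(z_2\mid y_2^b)}{g_{b0}(y_2^b,z_2)\,K_2^{b1}(z_2^b\mid y_2^b)}.
\]
Set
\[
\rho_b=\frac{\alpha_1\,B(z_1^1,z_2^b)}{\alpha_0\,B(z_1^0,z_2^b)}.
\]
If $P_{1b}(\xi_{1b})>0$ and $r_{0b}>0$, then $r_{1b}=\rho_b\,r_{0b}$. Since $\psi(0)=1$, the following inequalities hold at every outcome:
\begin{align}
\psi(\rho_0)&\le\psi(r_{10})+\psi(r_{00}),\label{eq:rho0}\\
\psi(r_{11})&\le\psi(\rho_1)+\psi(r_{01})+\mathbf 1\{P_{11}(\xi_{11})=0\}.\label{eq:r11}
\end{align}
The point is that $\rho_b$ is one and the same function of $(h,z_2^b)$ for both values of $b$. Claim~\ref{clm:swap}, \eqref{eq:rho0}, and \eqref{eq:sixty} thus give
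\[
\E\,\psi(\rho_1)\le\E\,\psi(\rho_0)+43\delta\le163\delta.
\]
By \eqref{eq:four}, the indicator in \eqref{eq:r11} has expectation at most $8\delta$. Hence $\E\,\psi(r_{11})\le(163+60+8)\delta=231\delta$. A last use of \eqref{eq:psi} and \eqref{eq:four} yields
\[
\dtv(P_{11},Q_{11})\le\E\,\psi(r_{11})+8\delta\le239\delta.\qedhere
\]
\end{proof}

\section{Distributed Simulation for Grid Disjointness}\label{sec:grid}

We now show that a short protocol gives rise to a decoupled family. We may assume that $N=2m$ is even, by fixing one row and one column to zero if necessary. Fix a deterministic protocol of cost $T$, with transcript $\Pi$.

\subsection{The eight distributions}

\paragraph{The input.}
Each cell independently receives a \emph{type}, which names one of its three bits uniformly at random. The named bit is $0$, and the other two are independent and uniform. The pattern $111$ never occurs, and each no-pattern has probability at least $1/12$. Given the types, all $3N^2$ bits are independent.

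\paragraph{The frame.}
The following choices, together called the \emph{frame}, are independent of each other and of the input and types. They are used only in the analysis.
\begin{itemize}
\item Each row and column player $v$ receives a uniform \emph{side} $\sigma(v)\in\{\sY,\sZ\}$. The center is always on side $\sY$.
\item The rows are put in a uniformly random order, and so are the columns.
\item Integers $s$ and $t$ are drawn uniformly from $\{0,\dots,m-1\}$.
\end{itemize}
The first $s$ rows and the first $t$ columns are \emph{pinned}. The next row $u$ and the next column $w$ are \emph{special}. All other players, including the center, are \emph{ordinary}. Write $x^*=(a^*,b^*,c^*)$ for the three bits of the cell $(u,w)$. The remaining bits are partitioned as follows.
\begin{itemize}
\item $R$ consists of the bits seen by a pinned player, and the bits shared by two ordinary players on different sides.
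\item $y_1$ and $z_1$ consist of the bits outside $x^*$ that $u$ shares with ordinary players on side $\sY$ and on side $\sZ$, respectively.
\item $y_2$ and $z_2$ are defined in the same way for $w$.
\item Every other bit is shared by two ordinary players on the same side. We call it \emph{internal} to that side.
\end{itemize}
Let $\Phi$ record the pinned players, the pair $(u,w)$, the sides of the ordinary players, and the types of all cells except $(u,w)$. Then $\Phi$ determines the partition above, and it is independent of $(\sigma(u),\sigma(w))$. Put
\[
\omega=(\Phi,R,\Pi).
\]
For $x\in\{0,1\}^3$, let $\p_x$ be the distribution of $(\omega,y,z)$ when the cell $(u,w)$ is overwritten with $x$ before the protocol is run. For a no-pattern, this is the same as conditioning on $x^*=x$.

\begin{proposition}\label{prop:decoupled}
The family $(\p_x)$ is $\delta$-decoupled with $\delta=7\sqrt T/m$.
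\end{proposition}

The proof rests on two information bounds. In both, the input is the random no-instance, with nothing overwritten. Mutual information is computed for a fixed frame and is conditioned on all the types, so that Fact~\ref{fact:info} applies. The symbol $\E$ denotes the average over the frame.

\subsection{Information about the special cell}

The first bound is an averaging argument over the position of the special cell.

\begin{lemma}\label{lem:cell}
Each of the following is at most $4T/m^2$:
\[
\E\, I(a^*;\Pi\mid R,y_2,z,b^*,c^*),\qquad
\E\, I(b^*;\Pi\mid R,y_1,z,a^*,c^*),\qquad
\E\, I(c^*;\Pi\mid R,y,a^*,b^*).
\]
\end{lemma}
\begin{proof}
Consider the third quantity. Let $S$ contain all bits except those $c_{ij}$ for which row $i$ and column $j$ are both unpinned and on side $\sZ$. The set $S$ depends only on the pinned players and on $\sigma$. Given these, $(u,w)$ is uniform over at least $m^2$ cells. So Fact~\ref{fact:info}(ii) gives
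\[
\E\, I(c^*;\Pi\mid S)\le T/m^2.
\]
On the event $\sigma(u)=\sigma(w)=\sZ$, the set $S$ contains $R,y,a^*,b^*$ and does not contain $c^*$. On this event Fact~\ref{fact:info}(i) gives $I(c^*;\Pi\mid R,y,a^*,b^*)\le I(c^*;\Pi\mid S)$. The event has probability $1/4$ and is independent of the left-hand side, which proves the bound.

For the second quantity, let $S$ contain all bits except those $b_{ij}$ for which column $j$ is unpinned and on side $\sY$. As before, $\E\, I(b^*;\Pi\mid S)\le T/m^2$. On the event $\sigma(w)=\sY$, the set $S$ contains $R,y_1,z,a^*,c^*$ and does not contain $b^*$. Here we use that the center is on side $\sY$, so that $z_2$ contains no bit of $b$. The same argument gives the bound $2T/m^2$. The first quantity follows by exchanging rows with columns and $a$ with $b$.
\end{proof}

\subsection{Information between the special players}

The second bound is where we use the pinned players, and where it matters that there are many rows and columns.

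\begin{lemma}\label{lem:pinning}
We have
\[
\E\, I(z_1;y_2,z_2\mid\Pi,R,y_1,x^*)+\E\, I(y_1;y_2,z_2\mid\Pi,R,z_1,x^*)\le 8T/m^2,
\]
and the same holds with the indices $1$ and $2$ exchanged.
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the displayed inequality. For $0\le k\le m$, let $R_k$ consist of the bits that are
\begin{itemize}
\item seen by a pinned column or by one of the first $k$ rows, or
\item shared by two players on different sides, neither of which is $w$.
\end{itemize}
In this definition $u$ is treated like any other row, with side $\sigma(u)$. Let $V$ be the view of $w$, and put
\[
J_k=I(V;\Pi\mid R_k).
\]
The sequence $J_0,\dots,J_m$ depends on neither $s$ nor $\sigma(w)$. We first bound its terms, and then compare the quantity in the lemma with its increments.

\begin{claim}\label{clm:J}
$\E\, J_k\le 2T/m$ for every $0\le k\le m$.
\end{claim}
\begin{proof}
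Split $V$ into $V^{\sY}$ and $V^{\sZ}$ according to the side of the other player who sees each bit. By the chain rule and Fact~\ref{fact:info}(i),
\[
J_k=I(V^{\sY};\Pi\mid R_k)+I(V^{\sZ};\Pi\mid R_k,V^{\sY})
\le I(V;\Pi\mid R_k,V^{\sZ})+I(V;\Pi\mid R_k,V^{\sY}).
\]
Define $\bar R_k$ like $R_k$, but without the words ``neither of which is $w$.'' Then $\bar R_k=R_k\cup V^{\sZ}$ if $\sigma(w)=\sY$, and $\bar R_k=R_k\cup V^{\sY}$ otherwise. Averaging over $\sigma(w)$ gives $\E\, J_k\le2\,\E\, I(V;\Pi\mid\bar R_k)$.

The set $\bar R_k$ does not depend on which unpinned column is $w$. There are at least $m$ unpinned columns, and their views are disjoint. Fact~\ref{fact:info}(ii) now gives $\E\, I(V;\Pi\mid\bar R_k)\le T/m$.
\end{proof}

Write $U=(y_1,z_1)$ and $W=(y_2,z_2)$. If $\sigma(u)=\sZ$ then $R_s=R\cup y_1\cup\{a^*\}$, and if $\sigma(u)=\sY$ then $R_s=R\cup z_1$. Averaging over $\sigma(u)$, the left-hand side of the lemma therefore equals
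\[
2\,\E\, I(U;W\mid\Pi,R_s,x^*).
\]
We have $R_{s+1}=R_s\cup U\cup\{a^*,c^*\}$ and $V\setminus R_s=W\cup\{b^*,c^*\}$. Using Fact~\ref{fact:info}(i) and the chain rule,
\begin{align*}
I(U;W\mid\Pi,R_s,x^*)
&=I(W;\Pi\mid R_{s+1},b^*)-I(W;\Pi\mid R_s,x^*)\\
&\le J_{s+1}-I(W;\Pi\mid R_s,b^*,c^*)\\
&=J_{s+1}-J_s+I(b^*,c^*;\Pi\mid R_s).
\end{align*}
The first two terms telescope when we average over $s$:
\[
\E[J_{s+1}-J_s]=\frac{\E\, J_m-\E\, J_0}{m}\le\frac{2T}{m^2}.
\]
For the last term, fix the whole frame except the order of the unpinned rows. This fixes $R_s$ and $V$, and leaves $u$ uniform over at least $m$ rows. The pairs $\{b_{iw},c_{iw}\}$ for different rows $i$ are disjoint subsets of $V$. By Fact~\ref{fact:info}(ii) and Claim~\ref{clm:J},
\[
\E\, I(b^*,c^*;\Pi\mid R_s)\le\frac{\E\, J_s}{m}\le\frac{2T}{m^2}.
\]
Adding the two estimates and multiplying by two proves the lemma.
\end{proof}

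\subsection{Simulate and infer}

We can now verify the three conditions and run the simulation.

\begin{proof}[Proof of Proposition~\ref{prop:decoupled}]
\emph{Condition (D1).} Fix $\omega$, $y$, and $z$, and let $\pi$ be the transcript recorded in $\omega$. By \eqref{eq:rectangle}, $\p_{abc}(\omega,y,z)$ is the probability of $\Phi$ times a sum over the internal bits. Each summand is the product of the probabilities of the individual bits outside $x^*$, given their types, and of one indicator for each player. The indicators are of five kinds.
\begin{itemize}
\item That of a pinned player depends only on $\omega$.
\item That of an ordinary player on side $\sY$ depends only on $\omega,y,a,b$ and the bits internal to $\sY$.
\item That of an ordinary player on side $\sZ$ depends only on $\omega,z$ and the bits internal to $\sZ$.
\item That of $u$ depends only on $\omega,y_1,z_1,a,c$. Call it $f_{ac}$.
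\item That of $w$ depends only on $\omega,y_2,z_2,b,c$. Call it $g_{bc}$.
\end{itemize}
The sum therefore splits into a product of two sums, one for each side. Let $B$ be the sum for side $\sZ$ times the probability of $z$. Let $A_{ab}$ be the sum for side $\sY$ times the pinned players' indicators and the probability of $(\Phi,R,y)$. This gives (D1) for all eight patterns.

\emph{Condition (D2).} Let $x,x'$ be no-patterns that differ only in $c$; the other two cases are identical. Since neither is $111$, one of their two common coordinates is $0$. Consider the event that the type of $(u,w)$ names this coordinate and that $(a^*,b^*)$ agrees with $x$. It has probability $1/6$. Given this event, $c^*$ is uniform and independent of $(\Phi,R,y)$, and its two values give the distributions $\p_x$ and $\p_{x'}$.

By Lemma~\ref{lem:cell}, the mutual information between $c^*$ and $(\omega,y)$ given the event is at most $24T/m^2$. If the two marginals on $(\omega,y)$ are at distance $d$, each is at distance $d/2$ from their average. Pinsker's inequality then shows that this information is at least $d^2/2$. Thus $d^2\le48T/m^2\le\delta^2$.

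\emph{Condition (D3).} Given $\Phi$ and $x^*$, the type of $(u,w)$ and the rest of the frame are independent of $(\omega,y,z)$. Hence the first term in Lemma~\ref{lem:pinning} equals
\[
\sum_{x\ne111}\Pr[x^*=x]\;I_{\p_x}(z_1;y_2,z_2\mid\omega,y_1).
\]
Each weight is at least $1/12$, so each information in this sum is at most $96T/m^2$. That information is the Kullback--Leibler divergence from $\p_x$ to the distribution obtained by resampling $z_1$ from $\p_x(z_1\mid\omega,y_1)$. By Pinsker's inequality, their distance is at most $\sqrt{48T}/m\le\delta$. The other three terms in Lemma~\ref{lem:pinning} handle $y_1$, $z_2$, and $y_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Overwriting the special cell with $110$ always gives a no-instance. Overwriting it with $111$ always gives a yes-instance with exactly one all-ones cell. A protocol with error at most $1/3$ accepts these two random inputs with probabilities that differ by at least $1/3$. Fix its public coins so that the difference is still at least $1/3$, and let $T$ be its cost.

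The output is a function of $\omega$. Proposition~\ref{prop:decoupled} and Theorem~\ref{thm:simulation} therefore give
\[
\frac13\le239\cdot\frac{7\sqrt T}{m},
\]
and so $T=\Omega(N^2)$.
\end{proof}

\section{Triangle Detection}\label{sec:triangle}

It remains to represent each cell by a potential triangle, without creating any other triangles. We use the following consequence of Behrend's construction.

\begin{fact}[\cite{Behrend46,CFL83}]\label{fact:behrend}
Any $M\ge2$ consecutive integers can be colored with $2^{O(\sqrt{\log M})}$ colors so that, whenever $d_1+d_2=2d_3$ and $d_1,d_2,d_3$ have the same color, we have $d_1=d_2=d_3$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Color $\{-n,\dots,n\}$ as in Fact~\ref{fact:behrend}, using $\chi=2^{O(\sqrt{\log n})}$ colors, and let $N=\lfloor n/(4\chi)\rfloor$. Consider an instance of grid disjointness of size $N$, and give the cell $(i,j)$ the color of $j-i$.

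For each color, build a tripartite graph with row vertices $\mathsf r_1,\dots,\mathsf r_N$, column vertices $\mathsf s_1,\dots,\mathsf s_N$, and middle vertices $\mathsf m_1,\dots,\mathsf m_{2N}$. Each cell $(i,j)$ of that color contributes the edges
\[
\mathsf r_i\mathsf m_{i+j}\ \text{ if }a_{ij}=1,\qquad
\mathsf m_{i+j}\mathsf s_j\ \text{ if }b_{ij}=1,\qquad
\mathsf r_i\mathsf s_j\ \text{ if }c_{ij}=1.
\]
Let $G$ be the disjoint union of these $\chi$ graphs, padded with isolated middle vertices to have $n$ vertices in all.

Every all-ones cell gives a triangle. Conversely, the edges of a triangle $\mathsf r_i\mathsf m_k\mathsf s_j$ come from the cells $(i,k-i)$, $(k-j,j)$, and $(i,j)$, which have the same color. Their differences satisfy
\[
(k-2i)+(2j-k)=2(j-i).
\]
Fact~\ref{fact:behrend} forces $k-2i=j-i$, so $k=i+j$ and the three cells coincide. The triangles of $G$ are thus in bijection with the all-ones cells.

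Row player $i$ knows the neighborhood of every copy of $\mathsf r_i$. Column player $j$ knows that of every copy of $\mathsf s_j$, and the center knows those of all middle vertices. They can therefore run any blackboard protocol for triangle detection on $G$ at no extra cost. By Theorem~\ref{thm:grid}, that cost is $\Omega(N^2)=n^2/2^{O(\sqrt{\log n})}$. The bound on the number of rounds follows from the last paragraph of Section~\ref{sec:model}.
\end{proof}

\appendix
\section{From triangles to non-bipartite subgraphs}\label{app:subgraphs}

Here we extend the lower bound to every non-bipartite graph $H$. The passage to the core of $H$ is a device that Alon~\cite{Alon02} used in property testing.

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Let $\mathrm{ex}(n,H)$ be the largest number of edges in an $n$-vertex graph with no copy of $H$. For $\ell=\Theta(\log n)$, Drucker, Kuhn, and Oshman~\cite{DKO14} detect any fixed $H$ in $O(1+\mathrm{ex}(n,H)/n)$ rounds of the broadcast congested clique. If $H$ is bipartite, then $\mathrm{ex}(n,H)=O(n^{2-\varepsilon})$ for some $\varepsilon>0$ depending on $H$~\cite{KST54}. So $O(n^{1-\varepsilon})$ rounds suffice in this case.

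Suppose now that $H$ is not bipartite. Among the subgraphs of $H$ to which $H$ has a homomorphism, let $C$ have the fewest vertices. By minimality, every homomorphism from $C$ to itself is a bijection, and hence an automorphism. The graph $C$ is not bipartite, so it contains a cycle $v_1v_2\cdots v_q$ with $q\ge3$.

Let $G$ be the tripartite graph of Section~\ref{sec:triangle}, with parts $V_1,V_2,V_3$. We build a graph $G'$ with one class of vertices for each vertex of $C$. The classes of $v_1$ and $v_2$ are $V_1$ and $V_2$. The classes of $v_3,\dots,v_q$ are copies of $V_3$, and all other classes are single vertices. Two classes are joined only if they correspond to an edge of $C$, as follows.
\begin{itemize}
\item For $v_1v_2$, $v_2v_3$, and $v_qv_1$, use the edges of $G$ between the corresponding parts.
\item For $v_iv_{i+1}$ with $3\le i<q$, join the two copies of each vertex of $V_3$.
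\item For every other edge of $C$, join the two classes completely.
\end{itemize}
The map $\phi\colon G'\to C$ that sends each vertex to its class is a homomorphism. By construction, $G$ has a triangle if and only if there is a homomorphism $\iota\colon C\to G'$ for which $\phi\circ\iota$ is the identity.

Obtain $G''$ from $G'$ by replacing each vertex by $|V(H)|$ copies and each edge by a complete bipartite graph. If $G$ has a triangle, then $H$ has a homomorphism to $G'$ through $C$, and so $G''$ contains $H$. Conversely, a copy of $H$ in $G''$ gives a homomorphism $\iota'\colon C\to G'$. Then $\theta=\phi\circ\iota'$ is an automorphism of $C$, and $\iota=\iota'\circ\theta^{-1}$ shows that $G$ has a triangle. Padding $G''$ with isolated vertices affects neither direction.

The graph $G''$ has $O(n)$ vertices. The neighborhood of each of them is either fixed or determined by the neighborhood of one vertex of $G$. A blackboard protocol that detects $H$ in $G''$ therefore detects triangles in $G$ at the same cost, and the lower bound of Section~\ref{sec:triangle} applies.
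\end{proof}

\end{document}
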